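\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amssymb,mathtools,amsthm}
\usepackage[margin=2.3cm]{geometry}
\usepackage{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\renewcommand{\P}{\mathbb P}
\newcommand{\HH}{\mathbb H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cZ}{\mathcal Z}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title{The Directed Spanning Forest for an arbitrary norm:\\ coalescence, rates and ends}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The \emph{directed spanning forest} (DSF) joins each point of a Poisson process in $\R^d$ to the nearest point above it. Garcia-Sanchez proved in 2025 that, for the $\ell^1$, $\ell^2$ and $\ell^\infty$ distances, it is a single tree when $d\leq3$ and has infinitely many trees when $d\geq4$. The other $\ell^p$ distances remained open for $d\geq3$. We prove this dichotomy for \emph{every} norm. The distance need not even be convex or symmetric, and the upper half-space may be replaced by a convex cone. We also show that there is no bi-infinite path in any dimension, and we make the dichotomy quantitative. For $d=3$, two trajectories started at a large distance $r\leq\sqrt t$ are still apart at height $t$ with probability asymptotic to $2\log r/\log t$. For $d\geq4$, we find the asymptotics of the probability that they ever meet, which is of order $r^{3-d}$. The main new tool is an exponential moment bound for a whole trajectory, derived from a packing property of its vertices.
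\end{abstract}

\section{Introduction}

Fix $d\geq2$ and let $\cN$ be a Poisson point process of intensity one in $\R^d$. We write points as $x=(\bar x,h(x))\in\R^{d-1}\times\R$ and call $h(x)=x\cdot e_d$ the \emph{height} of $x$. We set $\HH^+(t)\coloneqq\{h>t\}$ and $\HH^-(t)\coloneqq\{h\leq t\}$, and $|\cdot|$ is the Euclidean norm. The model has two parameters:
\begin{itemize}
\item a \emph{gauge}, that is, a continuous function $\|\cdot\|:\R^d\to\R_+$ that vanishes only at $0$ and satisfies $\|rx\|=r\|x\|$ for $r\geq0$;
\item a non-empty open convex cone $\cC\subset\HH^+(0)$ with apex $0$.
\end{itemize}
For $x\in\R^d$, let $\Psi(x)$ be the point $y\in\cN\cap(x+\cC)$ that minimizes $\|y-x\|$. Ties have probability zero and are broken lexicographically. The \emph{Directed Spanning Forest} (DSF) is the graph on $\cN$ with edges $(x,\Psi(x))$. The \emph{trajectory} from $x$ is the sequence $x,\Psi(x),\Psi^2(x),\dots$, and two vertices lie in the same tree exactly when their trajectories meet. The \emph{$\ell^p$ DSF} is the case where the gauge is the $\ell^p$ norm and $\cC=\HH^+(0)$.

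The Euclidean model is due to Baccelli and Bordenave \cite{BB}. Its conjectured topology, recorded for instance in \cite{Fla}, is a single tree for $d\leq3$, infinitely many trees for $d\geq4$, and no bi-infinite path in any dimension. Coupier and Tran \cite{CT} settled the Euclidean plane. Coupier, Saha, Sarkar and Tran \cite{CSST} then built a renewal structure for that case, bounded the tail of the coalescence time, and proved convergence to the Brownian web. Pal and Saha \cite{PS} studied the planar $\ell^\infty$ model. Single trajectories directed by planar cones appear in \cite{BM,GJJ}. The same transition between dimensions $3$ and $4$ is known for drainage networks with a lattice or Markovian structure \cite{FLT,GRS,RSS}.

The closest work to ours, and to our knowledge the best result beyond the plane, is that of Garcia-Sanchez \cite[Theorem 1.1]{GS}. It determines the number of trees of the $\ell^p$ DSF for all $p$ when $d=2$, and for $p\in\{1,2,\infty\}$ when $d\geq3$. The remaining exponents are left open there, and bi-infinite paths are not treated. The later paper \cite{GS2} shows that coalescence and absence of bi-infinite paths are equivalent for a large class of planar forests. Our main result gives the whole conjectured picture for every choice of the parameters.

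\begin{Theorem}\label{thm_main}
For every gauge and every cone as above, the following holds almost surely. If $d\in\{2,3\}$, the DSF is a single tree. If $d\geq4$, it has infinitely many trees. In all dimensions it contains no bi-infinite path, and each of its trees has exactly one end.
\end{Theorem}

This covers the $\ell^p$ DSF for all $p\in[1,\infty]$ and all $d\geq2$, as well as the exponents $0<p<1$. No symmetry is assumed, so trajectories may have a horizontal drift.

The horizontal gap between two trajectories resembles a centered random walk in $\R^{d-1}$ killed near the origin. Our second result shows that this comparison also gives the correct rates. For $z\in\R^{d-1}$, let $T_z$ be the height of the first common vertex of the trajectories from $(z,0)$ and $0$, with $T_z=\infty$ if there is none.

\begin{Theorem}\label{thm_rates}
For every gauge and every cone, there are constants $c,C,r_0>0$ with the following properties.
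\begin{itemize}
\item[(i)] If $d=2$, then for $r_0\leq|z|\leq\sqrt t$,
\[c\,\frac{|z|}{\sqrt t}\leq\P(T_z>t)\leq C\,\frac{|z|}{\sqrt t}.\]
\item[(ii)] If $d=3$, there is a function $\alpha(z)=\log|z|+O(1)$ such that, uniformly for $r_0\leq|z|\leq\sqrt t$,
\[\P(T_z>t)=\frac{2\alpha(z)}{\log t}\left(1+O\Big(\frac{\log\log t}{\log t}\Big)\right).\]
\item[(iii)] If $d\geq4$, there is a positive definite quadratic form $\mathsf q$ on $\R^{d-1}$ such that
\[\P(T_z<\infty)\sim\mathsf q(z)^{(3-d)/2}\quad\text{as }|z|\to\infty.\]
For the $\ell^p$ DSF, $\mathsf q(z)$ is a multiple of $|z|^2$.
\end{itemize}
\end{Theorem}

For the $\ell^p$ DSF, the upper bound in (i) is known from \cite{CSST,PS,GS}. We know of no earlier version of (ii) or (iii), even for the Euclidean norm. Part (ii) is the analogue of the Erd\H os--Taylor estimate for the planar random walk \cite{ET}.

The difficulty of the model is that each edge reveals an empty region, which constrains the later steps. One must show that these regions do not pile up while the trajectory fails to gain height. In \cite{GS} this is done one step at a time, by a stochastic domination for the height gained in a step. The geometric lemma behind that domination is false for $p=d=3$ \cite[Appendix A]{GS}. We do not decide whether the domination itself extends. Instead we prove that the trajectory $(y_j)_{j\geq0}$ from the origin satisfies
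\begin{equation}\label{eq_intro}
\E\exp\Big(\lambda\sum_{j:\,h(y_j)\leq t}\big(1+\|y_{j+1}-y_j\|^{3/2}\big)\Big)\leq Ce^{\Lambda t}
\end{equation}
for some $\lambda,\Lambda>0$. Two facts lead to this bound. First, after a step of length $r$ from $x$, the trajectory never comes closer than $r$ to $x$. Empty regions of comparable size therefore have bounded overlap, and the density of a trajectory is bounded by a product over its steps. Second, the heights are ordered, so that integrating $n$ of them over $[0,t]$ gives $t^n/n!$, as in the usual count of increasing sequences of Poisson points.

\subsection*{Structure of the paper and outline of the proofs}

Section \ref{sec_exploration} sets up the exploration of two trajectories, with the \emph{history sets} of \cite{CSST,GS}. We index it by height rather than by the number of steps. In Section \ref{sec_good} we prove \eqref{eq_intro} and deduce that the history set is thin at a positive fraction of the levels.

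In Section \ref{sec_renewal} we use these levels to extract a Markov chain from the gap between the trajectories. Forcing a renewal when the history is thin, and comparing environments inside disjoint tubes, are ideas from \cite{CSST,RSS,GS}. We modify the renewal event so that the chain is exactly Markov at all distances.

Sections \ref{sec_low} and \ref{sec_high} treat $d\leq3$ and $d\geq4$. As in \cite{GRS,RSS,GS}, we use Lyapunov functions. To obtain rates we take perturbations of harmonic functions, following the classical method of Lamperti (see \cite{MPW}). Section \ref{sec_ends} excludes bi-infinite paths. No result of the earlier papers on the DSF is used in the proofs.

\section{The exploration process}\label{sec_exploration}

We write $B(x,r)$ and $\overline B(x,r)$ for open and closed Euclidean balls, and $\vol$ for Lebesgue measure. Constants $c,C>0$ may change from line to line. They depend only on $d$, the gauge, the cone, and any parameter shown as a subscript. We often use the Mecke formula \cite[Theorem 4.4]{LP}: for measurable $f\geq0$,
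\[\E\sum_{\substack{y_1,\dots,y_n\in\cN\\\text{distinct}}}f(y_1,\dots,y_n,\cN)=\int\E f\big(y_1,\dots,y_n,\cN\cup\{y_1,\dots,y_n\}\big)\,dy_1\cdots dy_n.\]

Pick $v\in\cC$ with $h(v)=1$. The shear $x\mapsto(\bar x-h(x)\bar v,h(x))$ preserves volumes and heights, fixes $\{h=0\}$ pointwise, and sends $v$ to $e_d$. Multiplying the gauge by a constant does not change the forest. We may therefore assume that, for some $0<a\leq1\leq b$,
\begin{equation}\label{eq_normal}
B(e_d,a)\subset\cC\qquad\text{and}\qquad|x|\leq\|x\|\leq b|x|\quad\text{for all }x.
\end{equation}
The map $\Psi$ makes sense in any locally finite configuration $\omega$. We set
\[\rho(x)\coloneqq\|\Psi(x)-x\|\qquad\text{and}\qquad K\coloneqq\{y\in\cC:\|y\|<1\}\subset B(0,1).\]
The region $x+\rho(x)K$ contains no point of $\omega$.

To steer trajectories we use a target ball inside a cylinder. For $m\geq1$, let $\ell_m\coloneqq(2m+1)/a$ and $R_m\coloneqq\lceil m+b(\ell_m+2m+1)\rceil$, and define
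\[D_m\coloneqq B(\ell_me_d,1),\qquad Q_m\coloneqq\{w:|\bar w|\leq R_m,\ 0<h(w)\leq R_m\}.\]
Note that $D_m\subset Q_m\cap\HH^+(m)$.

\begin{Lemma}\label{lem_funnel}
Suppose that $|\bar x|\leq m$, that $|h(x)|\leq m$, and that $\omega$ has a point in $D_m$. Then $w=\Psi(x)$ satisfies $|\bar w|\leq R_m$ and $|h(w)|\leq R_m$. In particular, $\Psi(x)\in Q_m$ if $h(x)\geq0$.
\end{Lemma}

\begin{proof}
For $y\in D_m$ we have $|y-x-\ell_me_d|<2m+1=a\ell_m$. By \eqref{eq_normal}, $y-x\in\cC$ and $\|y-x\|\leq R_m-m$. Hence $|\Psi(x)-x|\leq\rho(x)\leq R_m-m$.
\end{proof}

Let $L\geq1$ be an integer. A \emph{state of height $L$} is a triple $s=(x_1,x_2,H)$, where the points $x_1,x_2$ and the Borel set $H$ lie in the slab $\{0\leq h\leq L\}$. Under $\P_s$ we follow the trajectories from $x_1$ and $x_2$ in the configuration
\[\omega\coloneqq\big((\cN\cap\HH^+(0))\setminus H\big)\cup\{x_1,x_2\}.\]
Let $\Gamma$ be the set of their vertices and $T$ the height of their first common vertex. Thus $T_z$ is distributed as $T$ for the state $s_z\coloneqq((z,0),0,\emptyset)$, which has height $1$.

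For an integer $t\geq L$, let $X_i(t)$ be the first vertex of trajectory $i$ in $\HH^+(t)$. It exists almost surely by Lemma \ref{lem_moment}, whose proof does not use the rest of this section. Define the \emph{history set} and the associated $\sigma$-field by
\[H_t\coloneqq\HH^+(t)\cap\bigcup_{x\in\Gamma,\ h(x)\leq t}\big(x+\rho(x)K\big),\qquad\cF_t\coloneqq\sigma\big(\omega\cap\HH^-(t),X_1(t),X_2(t)\big).\]
An initial piece of a trajectory is unchanged when points that it does not visit are deleted. So the two trajectories up to $X_1(t)$ and $X_2(t)$ are $\cF_t$-measurable, and $(\cF_t)_{t\geq L}$ is a filtration. The next statement is our version of the resampling property of \cite{CSST} and \cite[Proposition 2.1]{GS}.

\begin{Proposition}\label{prop_resample}
Given $\cF_t$, the set $(\omega\cap\HH^+(t))\setminus\{X_1(t),X_2(t)\}$ is a Poisson process of intensity one on $\HH^+(t)\setminus H_t$.
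\end{Proposition}

\begin{proof}
Condition on $\omega^-\coloneqq\omega\cap\HH^-(t)$. Since $t\geq L$, the set $\omega^+\coloneqq\omega\cap\HH^+(t)$ is still a Poisson process. Call a set $\xi\subset\HH^+(t)$ of one or two points \emph{admissible} if, in the configuration $\omega^-\cup\xi$, both trajectories enter $\HH^+(t)$ and $\xi$ is the set of their entrance points. Let $H(\xi)$ be the history set in that configuration.

Put $\Xi\coloneqq\{X_1(t),X_2(t)\}$. Then $\Xi=\xi$ if and only if $\xi$ is admissible, $\xi\subset\omega^+$, and $\omega^+\setminus\xi$ avoids $H(\xi)$. The only exception is a tie, which requires a point of $\omega^+\setminus\xi$ to lie in a null set determined by $\omega^-$ and $\xi$. For $f\geq0$, the Mecke formula gives
\[\E_s[f(\Xi,\omega^+\setminus\Xi)\mid\omega^-]=\sum_{k=1}^2\frac1{k!}\int_{\HH^+(t)^k}\mathbf 1_{\xi\text{ admissible}}\,e^{-\vol H(\xi)}\,\E_s[f(\xi,\omega^+\setminus H(\xi))\mid\omega^-]\,d\xi,\]
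which is the claim.
\end{proof}

\section{Good levels}\label{sec_good}

Given $\kappa\geq1$, we say that an integer $t\geq L$ is a \emph{good level} if
\[h(x)+\rho(x)\leq t+\kappa\quad\text{for all }x\in\Gamma\text{ with }h(x)\leq t.\]
This event belongs to $\cF_t$. On it, $H_t$, $X_1(t)$ and $X_2(t)$ all lie in $\HH^-(t+\kappa)$. Define also the \emph{energy}
\[\cE(t)\coloneqq\sum_{x\in\Gamma,\ h(x)\leq t}\big(1+\rho(x)^{3/2}\big).\]
The aim of this section is the following result, which takes the place of \cite[Proposition 3.1]{GS}.

\begin{Proposition}\label{prop_good}
There exist $\kappa\geq1$ and $\Lambda_1>0$ such that, for every $L$, every state $s$ of height $L$ and every integer $n\geq L$, the following holds with $\P_s$-probability at least $1-C_Le^{-n}$: we have $\cE(n)\leq\Lambda_1n$, and $[L,n]$ contains at least $n/2-L$ good levels.
\end{Proposition}

It matters that $\kappa$ does not depend on $L$, because we will later choose $L$ as a function of $\kappa$.

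\subsection{A packing inequality}

Fix $\theta\in(0,1)$ and a ball $K_0\subset K\cap\HH^+(\theta)$, and set
\[\lambda\coloneqq\frac{\vol K_0}{16(4b+1)^d}.\]
For a sequence $y_0,\dots,y_n$, write $r_j\coloneqq\|y_{j+1}-y_j\|$. Call the sequence \emph{separated} if $\|y_j-y_i\|\geq r_i$ whenever $i<j$. Every piece of a trajectory is separated. Indeed, $\cC$ is stable under addition, so $y_j$ belongs to $y_i+\cC$ and competes in the definition of $\Psi(y_i)$.

\begin{Lemma}\label{lem_packing}
If $y_0,\dots,y_n$ is separated and $I\subset\{j<n:r_j\geq1\}$, then
\[\vol\bigcup_{j\in I}(y_j+r_jK_0)\geq4\lambda\sum_{j\in I}r_j^{3/2}.\]
\end{Lemma}

\begin{proof}
Denote the left-hand side by $v$. For $k\geq0$, let $I_k\coloneqq\{j\in I:2^k\leq r_j<2^{k+1}\}$. By separation and \eqref{eq_normal}, the balls $B(y_j,2^{k-1}/b)$ with $j\in I_k$ are disjoint. If $w\in y_j+r_jK_0$, the $j$-th of these balls lies in $B(w,2^{k+1}+2^{k-1}/b)$. Comparing volumes, we see that each $w$ is covered by at most $(4b+1)^d$ of the sets $y_j+r_jK_0$ with $j\in I_k$. As $d\geq2$, it follows that
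\[v\geq\frac{\vol K_0}{(4b+1)^d}\sum_{j\in I_k}r_j^d\geq16\lambda\,2^{k/2}\sum_{j\in I_k}r_j^{3/2}.\]
Multiply by $2^{-k/2}$ and sum over $k$, using $\sum_{k\geq0}2^{-k/2}\leq4$.
\end{proof}

\subsection{An exponential moment for the energy}

\begin{Lemma}\label{lem_moment}
There exists $\Lambda>0$ such that, for every $L$, every state $s$ of height $L$ and every $t\geq L$,
\[\E_s\,e^{\lambda\cE(t)}\leq C_Le^{\Lambda t}.\]
In particular, $\Gamma\cap\HH^-(t)$ is almost surely finite.
\end{Lemma}

\begin{proof}
We first reduce to one trajectory. Let $\cE_i(t)$ be the energy of the single trajectory from $x_i$ in $\omega^0\coloneqq(\cN\cap\HH^+(0))\setminus H$, and suppose that $h(x_1)\leq h(x_2)$. The trajectory from $x_2$ is the same in $\omega$ and in $\omega^0$. The trajectory from $x_1$ is also the same until it possibly jumps to $x_2$, and such a jump is no longer than the step it replaces. Hence $\cE(t)\leq\cE_1(t)+\cE_2(t)$. By the Cauchy--Schwarz inequality, it suffices to bound $\E e^{2\lambda\cE_i(t)}$.

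Let $(y_j)_{j\geq0}$ be the trajectory from $y_0=x_i$ in $\omega^0$, and for $n\geq1$ set
\[u_n\coloneqq\E\Big[\mathbf 1_{h(y_{n-1})\leq t}\prod_{j<n}e^{2\lambda(1+r_j^{3/2})}\Big].\]
If $\sum_nu_n<\infty$, then almost surely only finitely many $y_j$ lie in $\HH^-(t)$, and $\E e^{2\lambda\cE_i(t)}\leq\sum_nu_n$.

Define $\chi(u)\coloneqq L/\theta$ for $u\leq L$ and $\chi(u)\coloneqq1$ for $u>L$. To a sequence $y_0,\dots,y_n$ with non-negative heights, associate $I\coloneqq\{j<n:r_j\geq\chi(h(y_j))\}$. For $j\in I$, the set $y_j+r_jK_0$ lies in $\HH^+(L)$, where $\omega^0$ and $\cN$ coincide. If the sequence is the beginning of the trajectory, then it is separated and these sets contain no point of $\cN$. The Mecke formula and Lemma \ref{lem_packing} give
\[u_n\leq\int_{\mathcal D}\prod_{j<n}e^{2\lambda(1+r_j^{3/2})}\prod_{j\in I}e^{-4\lambda r_j^{3/2}}\,dy_1\cdots dy_n,\]
where $\mathcal D\coloneqq\{0<h(y_1)<\dots<h(y_{n-1})\leq t\}$. Put $w(u)\coloneqq\exp(2\lambda+4\lambda\chi(u)^{3/2})$. Whether or not $j\in I$, the total factor with index $j$ is at most
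\[w(h(y_j))\,e^{-2\lambda r_j^{3/2}}\leq w(h(y_j))\,e^{-2\lambda|y_{j+1}-y_j|^{3/2}}.\]
Let $J_k\coloneqq\int_{\R^k}e^{-2\lambda|y|^{3/2}}dy$. Integrating over $y_n$ gives a factor $J_d$. Integrating successively over $\bar y_{n-1},\dots,\bar y_1$ gives at most $J_{d-1}$ each time. Only the ordered heights remain, so
\[u_n\leq w(0)J_d\,\frac1{(n-1)!}\Big(J_{d-1}\int_0^tw(u)\,du\Big)^{n-1}.\]
Since $\int_0^tw\leq Lw(0)+e^{6\lambda}t$, summing over $n$ proves the lemma with $\Lambda\coloneqq J_{d-1}e^{6\lambda}$.
\end{proof}

\subsection{Proof of Proposition \ref{prop_good}}

Set $\Lambda_1\coloneqq(\Lambda+1)/\lambda$ and $\kappa\coloneqq\lceil4\Lambda_1^2\rceil$. By Lemma \ref{lem_moment} and Markov's inequality, $\P_s(\cE(n)>\Lambda_1n)\leq C_Le^{-n}$.

An integer of $[L,n]$ that is not good belongs to $[h(x),h(x)+\rho(x)-\kappa)$ for some $x\in\Gamma$ with $h(x)\leq n$ and $\rho(x)>\kappa$. The number of integers in this interval is at most
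\[\rho(x)-\kappa+1\leq\rho(x)\leq\kappa^{-1/2}\rho(x)^{3/2}.\]
So at most $\kappa^{-1/2}\cE(n)$ integers of $[L,n]$ are not good. When $\cE(n)\leq\Lambda_1n$, this number is at most $n/2$.\qed

\section{Renewal decomposition}\label{sec_renewal}

From now on $\kappa$ is given by Proposition \ref{prop_good}. We set $R\coloneqq R_\kappa$ and $R'\coloneqq R_R$, so that $\kappa<R<R'$. We will build a Markov chain on $\cZ\cup\{\dagger\}$, where $\cZ\coloneqq\{z\in\R^{d-1}:|z|>2R\}$ and the absorbing point $\dagger$ records coalescence.

\subsection{Renewal and merging events}

Let $\tau_1$ be the first good level, and let $\tau_{k+1}$ be the first good level that is at least $\tau_k+R'$. These stopping times are almost surely finite by Proposition \ref{prop_good}. At $t=\tau_k$, write $X_i=X_i(t)$. For $z\in\R^{d-1}$ and $m\geq\kappa$, let $A(z,m)$ be the event that the cylinder $(z,t)+Q_m$ contains exactly one point of $\omega\setminus\{X_1,X_2\}$ and that this point lies in $(z,t)+D_m$. We define an event $A_k$ according to two cases.
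\begin{itemize}
\item If $|\bar X_1-\bar X_2|>2R$, then $A_k\coloneqq A(\bar X_1,\kappa)\cap A(\bar X_2,\kappa)$, and we call it a \emph{renewal}. The two cylinders are disjoint. On $A_k$, Lemma \ref{lem_funnel} shows that $\Psi(X_i)$ is the point in the $i$-th target ball.
\item If $|\bar X_1-\bar X_2|\leq2R$, then $A_k\coloneqq A(\frac12(\bar X_1+\bar X_2),R)$, and we call it a \emph{merger}. On $A_k$, let $Y$ be the point in the target ball. Lemma \ref{lem_funnel} gives $\Psi(X_i)\in\{X_1,X_2,Y\}$. So both trajectories visit $Y$, and $T\leq t+R'$.
\end{itemize}
The second case includes $X_1=X_2$. In both cases the target balls lie in $\HH^+(t+\kappa)$, hence avoid $H_t$, and the cylinders have fixed volumes. Proposition \ref{prop_resample} therefore gives a constant $p_0\in(0,1)$ such that
\begin{equation}\label{eq_p0}
\P_s(A_k\mid\cF_{\tau_k})\geq p_0.
\end{equation}
Moreover $A_k\in\cF_{\tau_{k+1}}$, since the cylinders lie in $\HH^-(\tau_k+R')$.

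Let $\sigma$ be the first $\tau_k$ for which $A_k$ occurs. We set $\zeta\coloneqq\bar X_1(\sigma)-\bar X_2(\sigma)\in\cZ$ if this event is a renewal, and $\zeta\coloneqq\dagger$ if it is a merger.

\subsection{Size of a block}

Let $W\coloneqq\cE(\sigma)$. Since $\rho\leq1+\rho^{3/2}$, every vertex $x$ of trajectory $i$ with $h(x)\leq\sigma$ satisfies
\begin{equation}\label{eq_range}
\overline B(x,\rho(x))\subset\overline B(x_i,W).
\end{equation}

\begin{Lemma}\label{lem_block}
Let $s$ be a state of height $L$ and put $z=\bar x_1-\bar x_2$. For all $r\geq0$,
\[\P_s(\sigma>r)+\P_s(W>r)+\P_s(\zeta\neq\dagger,\ |\zeta-z|>r)\leq C_Le^{-cr},\qquad\P_s(\zeta=\dagger)\leq C_Le^{-c|z|}.\]
\end{Lemma}

\begin{proof}
Every good level lies in one of the intervals $[\tau_k,\tau_k+R')$. On the event of Proposition \ref{prop_good}, at least $(n/2-L)/R'$ of the $\tau_k$ are therefore at most $n$. By \eqref{eq_p0},
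\[\P_s(\sigma>n)\leq C_Le^{-n}+(1-p_0)^{(n/2-L)/R'}.\]
Next, $\P_s(W>\Lambda_1n)\leq\P_s(\sigma>n)+\P_s(\cE(n)>\Lambda_1n)$. Finally, \eqref{eq_range} gives $|\bar X_1(\sigma)-\bar X_2(\sigma)-z|\leq2W$. So a renewal has $|\zeta-z|\leq2W$, and a merger requires $2W\geq|z|-2R$.
\end{proof}

\subsection{The renewal chain}

For $z\in\cZ$, let $\P^z$ be the mixture of the laws $\P_s$, with $L=R$, in which
\[H=\big((z,0)+Q_\kappa\big)\cup Q_\kappa\]
and $x_1,x_2$ are independent and uniform in $(z,0)+D_\kappa$ and $D_\kappa$, respectively. Define a Markov kernel by $P(z,\cdot)\coloneqq\P^z(\zeta\in\cdot)$ and $P(\dagger,\dagger)\coloneqq1$. Its increments are described by the sub-probability measures
\[\mu_z\coloneqq\P^z(\zeta\neq\dagger,\ \zeta-z\in\cdot\,).\]

\begin{Theorem}\label{thm_chain}
Under each $\P_s$ there is a Markov chain $(Z_n)_{n\geq0}$ with kernel $P$ and $Z_0=\zeta$. Writing $\nu\coloneqq\inf\{n\geq0:Z_n=\dagger\}$, we have the following.
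\begin{itemize}
\item[(a)] Almost surely, $T<\infty$ if and only if $\nu<\infty$. There is $\varepsilon\in(0,1)$ such that, for all states of height $1$ and all $t\geq0$,
\[\P_s(\nu>t)\leq\P_s(T>t)\leq\P_s(\nu>\varepsilon t)+Ce^{-ct}.\]
\item[(b)] $P(z,\dagger)$ is bounded away from $0$ on each bounded subset of $\cZ$.
\item[(c)] For $z\in\cZ$ and $r\geq0$, we have $\mu_z(\{w:|w|>r\})\leq Ce^{-cr}$ and $P(z,\dagger)\leq Ce^{-c|z|}$.
\item[(d)] There is a probability measure $\mu$ on $\R^{d-1}$ with $\|\mu_z-\mu\|_{\mathrm{TV}}\leq Ce^{-c|z|}$. It has an exponential tail, is invariant under $w\mapsto-w$, and is absolutely continuous.
\end{itemize}
\end{Theorem}

\begin{proof}
Condition on $\cF_{\tau_k}$, which determines $A_1,\dots,A_{k-1}$, and on a renewal at $t=\tau_k$. The set $H_t$ and the points $X_i(t)$ lie in $\HH^-(t+\kappa)$. By Proposition \ref{prop_resample}, the configuration in $\HH^+(t+\kappa)$ consists of one uniform point $\Psi(X_i(t))$ in each target ball and a Poisson process outside the two cylinders, all independent. After translation by $-(\bar X_2(t),t)$, this is the law of $\omega\cap\HH^+(\kappa)$ under $\P^z$, with $z=\bar X_1(t)-\bar X_2(t)$. Under $\P^z$, the trajectories, $\sigma$ and $\zeta$ depend only on $\omega\cap\HH^+(\kappa)$.

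We can therefore restart the construction from $\Psi(X_1(t))$ and $\Psi(X_2(t))$ after each renewal. This gives levels $\sigma_n$ and outcomes $Z_n$, with $(\sigma_0,Z_0)=(\sigma,\zeta)$, and we freeze both after the first merger. Given the pairs up to index $n$, and if $Z_n\neq\dagger$, the pair $(\sigma_{n+1}-\sigma_n,Z_{n+1})$ has the law of $(\sigma,\zeta)$ under $\P^{Z_n}$.

\emph{(a)} If $\nu>n$, the trajectories enter $\HH^+(\sigma_n)$ at different points, so $T>\sigma_n\geq n+1$. If $\nu\leq n$, then $T\leq\sigma_n+R'$. This proves the equivalence and the lower bound. For states of height $1$, Lemma \ref{lem_block} gives $\E_se^{c\sigma_n}\leq C^{n+1}$. Hence $\P_s(\sigma_{\lfloor\varepsilon t\rfloor}>t-R')$ decays exponentially in $t$ if $\varepsilon$ is small, and the upper bound follows.

\emph{(b)} Let $|z|\leq r$ and $m\coloneqq r+R$. The ball $D_m$ avoids $H$. So with $\P^z$-probability at least $\vol(D_m)e^{-\vol Q_m}$, the cylinder $Q_m$ contains exactly one point $y$ of $\omega\setminus\{x_1,x_2\}$, and $y\in D_m$. By Lemma \ref{lem_funnel}, both trajectories then reach $y$, and their only earlier vertices are among $x_1,x_2$. Thus $X_1(t)=X_2(t)$ for all $t\geq R$. No renewal can occur, and $\zeta=\dagger$.

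\emph{(c)} This follows from Lemma \ref{lem_block}, since $|\bar x_1-\bar x_2-z|\leq2$ under $\P^z$.

\emph{(d)} Let $r>R+1$ and $|z|,|z'|>2r$, and consider the tubes $\mathcal T_z\coloneqq\{w:|\bar w-z|\leq r\}$. The tubes $\mathcal T_z$ and $\mathcal T_0$ are disjoint, and each contains one of the two cylinders of $H$. So the law under $\P^z$ of
\[\big((\omega\cap\mathcal T_z)-(z,0),\ \omega\cap\mathcal T_0\big)\]
does not depend on $z$. Couple $\P^z$ and $\P^{z'}$ so that these pairs agree.

Suppose that $W\leq r-R-1$ in the first configuration. By \eqref{eq_range}, each step from a vertex of height at most $\sigma$ is determined by the points within distance $r-R$ of the axis of its tube. The second configuration thus has the same steps, and the same good levels up to $\sigma$. At each of these levels, and in both configurations, $|\bar X_1-\bar X_2|>2r-2(r-R)=2R$ and the two renewal cylinders lie in the tubes. Hence the first renewal occurs at the same level in both, and $\zeta-z=\zeta'-z'$. Lemma \ref{lem_block} now gives
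\[\|\mu_z-\mu_{z'}\|_{\mathrm{TV}}\leq Ce^{-cr}.\]
So $\mu_z$ converges at the stated rate as $|z|\to\infty$. By (c), the limit $\mu$ is a probability measure with an exponential tail.

Exchanging the labels of the trajectories and translating by $-(z,0)$ turns $\P^z$ into $\P^{-z}$ and $\zeta$ into $-\zeta$. Thus $\mu_{-z}$ is the reflection of $\mu_z$, and $\mu$ is symmetric. Finally, at a renewal $\zeta=\bar y-\bar y'$ for two distinct points $y,y'\in\cN$. By the Mecke formula, almost surely no such difference falls in a given null set. So each $\mu_z$ is absolutely continuous, and so is $\mu$.
\end{proof}

\subsection{Drift estimates}

The covariance matrix $\Sigma$ of $\mu$ is invertible, because $\mu$ is absolutely continuous. Set $|z|_*\coloneqq|\Sigma^{-1/2}z|$, with the convention $|\dagger|_*\coloneqq0$. For a function $f$ on $\cZ\cup\{\dagger\}$, write $\cL f\coloneqq Pf-f$.

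\begin{Lemma}\label{lem_drift}
Let $f(z)=u(|z|_*)$, where $u:\R_+\to\R$ is continuous and $u(r)=r^\gamma$ for large $r$, with $\gamma\leq2$. Then $\cL f$ is bounded on bounded sets and, as $r=|z|_*\to\infty$,
\[\cL f(z)=\tfrac12\gamma(\gamma+d-3)r^{\gamma-2}+O(r^{\gamma-3}).\]
If instead $u(r)=\log r$ for large $r$, the same holds with right-hand side $\frac12(d-3)r^{-2}+O(r^{-3})$.
\end{Lemma}

\begin{proof}
The function $f$ grows at most quadratically. Parts (c) and (d) of Theorem \ref{thm_chain} give local boundedness and
\[\cL f(z)=\int_{|w|_*\leq r/2}\big(f(z+w)-f(z)\big)\,\mu(dw)+O(e^{-cr}).\]
Expand the integrand to second order. The remainder is $O(r^{\gamma-3}|w|^3)$, with $\gamma=0$ for the logarithm. The linear term integrates to zero by symmetry. Up to $O(e^{-cr})$, the quadratic term integrates to half the Laplacian of $f$ in the coordinates $\Sigma^{-1/2}z$, which is $\frac12\big(u''(r)+\frac{d-2}{r}u'(r)\big)$.
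\end{proof}

Let $g(r)\coloneqq r^{3-d}$ if $d\neq3$ and $g(r)\coloneqq\log r$ if $d=3$, and set
\[g_\pm(r)\coloneqq g(r)\pm\operatorname{sgn}(2d-5)\,r^{5/2-d}.\]
Choose $M_0\geq2$ such that, on $[M_0,\infty)$, we have $g/2\leq g_\pm\leq2g$ and the functions $g_\pm$ are increasing if $d\leq3$ and decreasing if $d\geq4$. On $\cZ\cup\{\dagger\}$, define
\[f_\pm(z)\coloneqq g_\pm(|z|_*\vee M_0)\qquad\text{and}\qquad F(z)\coloneqq|z|_*^2.\]
By Lemma \ref{lem_drift},
\[\cL f_\pm(z)=\pm\frac{|2d-5|}8|z|_*^{1/2-d}+O(|z|_*^{-d}),\qquad\cL F(z)=d-1+O(|z|_*^{-1}).\]
These three drifts are therefore bounded, and we can fix $M\geq M_0$ such that
\begin{equation}\label{eq_signs}
\cL f_-(z)\leq0\leq\cL f_+(z)\quad\text{and}\quad\cL F(z)\geq\tfrac12\qquad\text{for }z\in\cZ\text{ with }|z|_*>M.
\end{equation}

\section{Coalescence in low dimensions}\label{sec_low}

Throughout this section $d\in\{2,3\}$. We prove the following.

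\begin{Theorem}\label{thm_low}
The DSF is almost surely a tree, and parts (i) and (ii) of Theorem \ref{thm_rates} hold.
\end{Theorem}

We first extend the inequalities \eqref{eq_signs} to all of $\cZ$. Let $G(z)\coloneqq g(|z|_*\vee M_0)$ on $\cZ$ and $G(\dagger)\coloneqq0$.

\begin{Lemma}\label{lem_UV}
There are functions $U,V\geq0$, vanishing at $\dagger$, such that on $\cZ$,
\[\cL V\leq0\leq\cL U,\qquad\cL(F-V)\geq\tfrac12,\qquad\tfrac12G-C\leq U\leq G\leq V\leq CG.\]
If $d=3$, then also $V-U\leq C$.
\end{Lemma}

\begin{proof}
Take $U\coloneqq(f_+-g_+(M))_+$. If $|z|_*\leq M$, then $U(z)=0$ and so $\cL U(z)\geq0$. Otherwise $\cL U(z)\geq\cL f_+(z)\geq0$.

Take $V\coloneqq f_--g_-(M_0)+\Theta\mathbf 1_{\cZ}$, so that $\cL V(z)=\cL f_-(z)-\Theta P(z,\dagger)$. The two drift inequalities involving $V$ follow from \eqref{eq_signs} when $|z|_*>M$. When $|z|_*\leq M$, they hold for $\Theta$ large by Theorem \ref{thm_chain}(b).

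Finally, $g_\pm(r)=r\mp\sqrt r$ for $d=2$ and $g_\pm(r)=\log r\pm r^{-1/2}$ for $d=3$. These formulas give the remaining bounds once $\Theta\geq g_-(M_0)+1$.
\end{proof}

\begin{Lemma}\label{lem_upper}
There is $r_1\geq M_0$ with the following property. Let $s$ be any state, and put $v\coloneqq\E_sV(Z_0)<\infty$ and $q_n\coloneqq\P_s(\nu>n)$. For $r\geq r_1$ and $n\geq1$,
\begin{equation}\label{eq_upper}
q_n\leq\P_s\Big(\exists k,\ |Z_k|_*\geq r\Big)+\frac{Cr^2v}{n\,g(r)}.
\end{equation}
In particular, $q_n\leq Cv/g(\sqrt n)$ for $n\geq r_1^2$.
\end{Lemma}

\begin{proof}
Let $\eta$ be the first $k$ such that $Z_k=\dagger$ or $|Z_k|_*\geq r$. Condition on $Z_0=z\in\cZ$ with $|z|_*<r$, since otherwise $\eta=0$. Optional stopping for $F-V$ gives
\[\tfrac12\E[\eta\wedge j]\leq\E F(Z_{\eta\wedge j})+V(z)\qquad\text{for all }j\geq0.\]
The function $u\mapsto u^2/g(u)$ is increasing on $[2,\infty)$, so $F\leq4r^2V/g(r)$ on $\{|w|_*\leq2r\}$. The event $|Z_{\eta\wedge j}|_*>2r$ requires a last jump longer than $r$ from a point of $\{|w|_*<r\}$. Summing over the time of that jump and using Theorem \ref{thm_chain}(c), we find that this event contributes at most $Ce^{-cr}\E[\eta\wedge j]$ to $\E F(Z_{\eta\wedge j})$. Since $V(Z_k)$ is a supermartingale, we obtain
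\[\big(\tfrac12-Ce^{-cr}\big)\E[\eta\wedge j]\leq\Big(\frac{4r^2}{g(r)}+1\Big)V(z).\]
For $r$ large this yields $\E_s\eta\leq Cr^2v/g(r)$, and \eqref{eq_upper} follows from Markov's inequality. By the maximal inequality for $V(Z_k)$, the first term of \eqref{eq_upper} is at most $v/g(r)$. Taking $r=\sqrt n$ gives the last claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_low}]
By Lemma \ref{lem_upper} and Theorem \ref{thm_chain}(a), $\P_s(T=\infty)=0$ for every state $s$. Any two points $x_1,x_2$ form a state $(x_1,x_2,\emptyset)$ after a vertical translation. So their trajectories in $\cN\cup\{x_1,x_2\}$ meet almost surely. By the Mecke formula, almost surely no two points of $\cN$ have disjoint trajectories, and the DSF is a tree.

For the rates, take $s=s_z$ with $r_0\leq|z|\leq\sqrt t$ and $r_0$ large. By Theorem \ref{thm_chain}(a), it suffices to estimate $q_n$ for $n=\lfloor t\rfloor$ and $n=\lfloor\varepsilon t\rfloor$. In both cases $n$ is large and $|z|^2\leq Cn$. The function $G$ is Lipschitz on $\cZ$, so Lemma \ref{lem_block} gives
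\begin{equation}\label{eq_start}
\E_sG(Z_0)=g(|z|_*)+O(1).
\end{equation}
It also gives $\E_sF(Z_0)\leq C|z|^2$. Since $\cL F$ is bounded and vanishes at $\dagger$,
\begin{equation}\label{eq_second}
\E_sF(Z_n)\leq C|z|^2+C\sum_{k<n}q_k.
\end{equation}

\emph{The case $d=2$.} Lemma \ref{lem_upper} and \eqref{eq_start} give $q_k\leq C|z|/\sqrt k$ for all $k\geq1$, this being trivial for $k<r_1^2$. That is the upper bound. Inserting it in \eqref{eq_second}, we get $\E_sF(Z_n)\leq C|z|\sqrt n$. Now $U(Z_k)$ is a submartingale and $U\leq C\sqrt F$. By the Cauchy--Schwarz inequality,
\[c|z|\leq\E_sU(Z_0)\leq\E_sU(Z_n)\leq C\big(q_n|z|\sqrt n\big)^{1/2},\]
so that $q_n\geq c|z|/\sqrt n$.

\emph{The case $d=3$.} The functions $P^kV$ decrease in $k$, and $P^kV\geq P^kU\geq U$. By dominated convergence, their limit $\Phi$ satisfies $P\Phi=\Phi$. Moreover $U\leq\Phi\leq V$, so $\Phi(\dagger)=0$ and $\Phi=G+O(1)$. Define
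\[\alpha=\alpha(z)\coloneqq\E_s\Phi(Z_0).\]
By \eqref{eq_start}, $\alpha=\log|z|+O(1)$. For $r_0$ large we also have $\alpha\geq1$ and $v\leq C\alpha$.

The maximal inequality for the non-negative martingale $\Phi(Z_k)$ bounds the first term of \eqref{eq_upper} by $\alpha/(\log r-C)$. Choosing $r=\sqrt{n/\log n}$, we obtain
\[q_n\leq\frac{2\alpha}{\log n}\Big(1+C\,\frac{\log\log n}{\log n}\Big).\]
For the lower bound, note that $\Phi\leq C+\frac12\log(1+F)$, and that $\E_sF(Z_n)\leq Cn$ by \eqref{eq_second}. Jensen's inequality, applied conditionally on $\{\nu>n\}$, gives
\[2\alpha=2\E_s\Phi(Z_n)\leq q_n\big(\log n+\log(1/q_n)+C\big).\]
Since $q_n\log(1/q_n)\leq1\leq\alpha$, this first shows that $q_n\geq1/(\log n+C)$. Hence $\log(1/q_n)\leq\log\log n+C$, and the same inequality yields
\[q_n\geq\frac{2\alpha}{\log n+\log\log n+C}.\]
As $\log n=\log t+O(1)$, part (ii) follows.
\end{proof}

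\section{Non-coalescence in high dimensions}\label{sec_high}

Throughout this section $d\geq4$. We prove the following.

\begin{Theorem}\label{thm_high}
Part (iii) of Theorem \ref{thm_rates} holds, and the DSF almost surely has infinitely many trees.
\end{Theorem}

For $z\in\cZ$, let $\pi(z)$ be the probability that the chain started at $z$ reaches $\dagger$. Set $\pi\coloneqq1$ on $\R^{d-1}\setminus\cZ$. We first find the order of $\pi$, and then its asymptotics.

\begin{Lemma}\label{lem_order}
For all $z\in\R^{d-1}$, we have $c(1+|z|)^{3-d}\leq\pi(z)\leq C(1+|z|)^{3-d}$.
\end{Lemma}

\begin{proof}
We may assume $z\in\cZ$. Let $V\coloneqq\min\{f_-,g_-(M)\}$. This function attains its maximum $g_-(M)$ at $\dagger$ and on $\{|w|_*\leq M\}$, so $\cL V\leq0$ there. Elsewhere $\cL V\leq\cL f_-\leq0$. Thus $V(Z_n)$ is a non-negative supermartingale, and $g_-(M)\pi(z)\leq V(z)$. This is the upper bound.

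Let $U\coloneqq f_++\Theta\mathbf 1_{\{\dagger\}}$. By \eqref{eq_signs} and Theorem \ref{thm_chain}(b), $U(Z_n)$ is a bounded submartingale when $\Theta$ is large. By Theorem \ref{thm_chain}(b) again, almost surely on $\{\nu=\infty\}$ the chain visits each bounded set finitely often, so that $U(Z_n)\to0$. Hence $f_+(z)\leq U(\dagger)\pi(z)$, which is the lower bound.
\end{proof}

The next proof uses the central limit theorem in total variation (see \cite{Pro}, and \cite{BC} for the multivariate form). It states that if $S_n$ is a sum of $n$ independent copies of a centered, absolutely continuous random vector with identity covariance, then the density of $S_n/\sqrt n$ converges in $L^1$ to the standard Gaussian density.

\begin{Lemma}\label{lem_asymp}
There is $\beta>0$ such that $\pi(z)\sim\beta|z|_*^{3-d}$ as $|z|\to\infty$.
\end{Lemma}

\begin{proof}
After a linear change of coordinates in $\R^{d-1}$, we may assume that $\Sigma$ is the identity. Let $\xi$ have law $\mu$, and set $\psi(z)\coloneqq\pi(z)-\E\pi(z+\xi)$. For $z\in\cZ$, the Markov property gives $\pi(z)=P(z,\dagger)+\int\pi(z+w)\,\mu_z(dw)$. Hence $|\psi(z)|\leq Ce^{-c|z|}$ by Theorem \ref{thm_chain}. For $r\geq1$, let $\pi_r(x)\coloneqq r^{d-3}\pi(rx)$. By Lemma \ref{lem_order}, $\pi_r(x)\leq C|x|^{3-d}$.

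\emph{Step 1: weak convergence.} Let $\varphi$ be smooth with compact support, and set $\varphi_r(x)\coloneqq r^2\,\E[\varphi(x)-\varphi(x-\xi/r)]$. A change of variables gives
\[\int\pi_r\varphi_r=\int r^{d-1}\psi(rx)\varphi(x)\,dx\longrightarrow\varphi(0)\int\psi\qquad\text{as }r\to\infty.\]
By Taylor's formula and the exponential tail of $\mu$, we have $\varphi_r\to-\frac12\Delta\varphi$ pointwise and $|\varphi_r(x)|\leq C_\varphi e^{-c|x|}$. Hence $|x|^{3-d}\varphi_r$ converges in $L^1(\R^{d-1})$.

The functions $|x|^{d-3}\pi_r$ are bounded in $L^\infty$. If $|x|^{d-3}\tilde\pi$ is any weak-$*$ limit point as $r\to\infty$, we conclude that $-\frac12\Delta\tilde\pi=(\int\psi)\delta_0$ in the sense of distributions. The function $\beta|x|^{3-d}$ solves the same equation for exactly one $\beta\in\R$. The difference is harmonic and vanishes at infinity, so it is zero. The limit point is therefore unique, and $\beta>0$ by Lemma \ref{lem_order}. In particular,
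\begin{equation}\label{eq_weak}
\int\pi_rf\longrightarrow\beta\int|x|^{3-d}f(x)\,dx\quad\text{for every }f\in L^1\text{ that vanishes near }0.
\end{equation}

\emph{Step 2: pointwise convergence.} Consider a sequence of points $z$ with $r\coloneqq|z|\to\infty$ and $z/r\to x$. It suffices to show that $r^{d-3}\pi(z)\to\beta$ along it. Fix $\delta\in(0,1)$ and put $n\coloneqq\lfloor\delta r^2\rfloor$. Let $(S_k)$ be the random walk from $0$ with step law $\mu$, and let $\eta\coloneqq\inf\{k:|S_k|>r/2\}$. The process $\pi(z+S_k)+\sum_{j<k}\psi(z+S_j)$ is a martingale, so
\[\pi(z)=\E\pi(z+S_{n\wedge\eta})+O(ne^{-cr}).\]
By Doob's inequality, $\P(\eta\leq n)\leq C\delta$. Outside an event of probability $Cne^{-cr}$, the first $n$ steps are all shorter than $r/4$. In that case $|z+S_{n\wedge\eta}|\geq r/4$, so $\pi(z+S_{n\wedge\eta})\leq Cr^{3-d}$. The same bound holds for $\pi(z+S_n)$ when $|S_n|\leq r/2$. It follows that
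\[r^{d-3}\pi(z)=\E\Big[\pi_r\Big(\frac{z+S_n}r\Big)\mathbf 1_{|S_n|\leq r/2}\Big]+O(\delta)+o(1).\]
Let $\mathcal G$ be a standard Gaussian vector. The density of $(z+S_n)/r$ converges in $L^1$ to that of $x+\sqrt\delta\,\mathcal G$, and the $\pi_r$ are uniformly bounded on $\{|y|\geq1/2\}$. By \eqref{eq_weak}, the last expectation converges to
\[\beta\,\E\big[|x+\sqrt\delta\,\mathcal G|^{3-d}\,\mathbf 1_{\sqrt\delta|\mathcal G|\leq1/2}\big].\]
Since $|x|=1$, this tends to $\beta$ as $\delta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_high}]
By Theorem \ref{thm_chain}(a),
\[\P(T_z<\infty)=\P_{s_z}(Z_0=\dagger)+\E_{s_z}[\pi(Z_0)\mathbf 1_{Z_0\neq\dagger}].\]
By Lemma \ref{lem_block}, we have $Z_0\neq\dagger$ and $|Z_0-z|\leq|z|^{1/2}$ outside an event of probability $C\exp(-c|z|^{1/2})$. Lemma \ref{lem_asymp} then gives (iii) with $\mathsf q(z)\coloneqq\beta^{2/(3-d)}|z|_*^2$. For the $\ell^p$ DSF, $\P(T_z<\infty)$ is invariant under permutations and sign changes of the coordinates of $z$. So is $\mathsf q$, which must then be a multiple of $|z|^2$.

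Now fix $k\geq2$ and consider the points $u_j\coloneqq jne_1$ for $1\leq j\leq k$. By (iii) and a union bound, their trajectories are pairwise disjoint with probability at least $1-Ck^2n^{3-d}$. In that case $\Psi(u_1),\dots,\Psi(u_k)$ lie in $k$ different trees. Letting $n\to\infty$ shows that there are almost surely at least $k$ trees, and $k$ is arbitrary.
\end{proof}

\section{Absence of bi-infinite paths}\label{sec_ends}

Here $d\geq2$ is arbitrary. Together with Theorems \ref{thm_low} and \ref{thm_high}, the next statement completes the proof of Theorem \ref{thm_main}.

\begin{Theorem}\label{thm_ends}
Almost surely, the DSF has no bi-infinite path and each of its trees has one end.
\end{Theorem}

The scheme is standard for drainage networks (see \cite{GRS} and the discussion in \cite{GS2}). Two infinite backward paths cannot merge, but if such paths existed, a local modification would make them merge. In the DSF, the point is to find a modification that leaves both paths intact.

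Call $x\in\cN$ \emph{deep} if there is an infinite sequence $x=w_0,w_1,\dots$ in $\cN$ with $\Psi(w_{j+1})=w_j$ for all $j$.

\begin{Lemma}\label{lem_deep}
Almost surely, each deep vertex is the image under $\Psi$ of exactly one deep vertex.
\end{Lemma}

\begin{proof}
Let each deep vertex $x$ send a unit mass to $\Psi(x)$. By invariance under integer translations, the expected mass sent from $[0,1)^d$ equals the expected mass received there, and it is at most $1$. Each deep vertex sends one unit and receives at least one. So it receives exactly one.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_ends}]
Suppose that deep vertices exist with positive probability. Every edge crosses a rational level. By stationarity, the set $\mathcal X$ of deep vertices $x$ with $h(x)\leq0<h(\Psi(x))$ is then non-empty with positive probability. It is almost surely not a singleton, since the horizontal position of its only point would have a translation-invariant law. Hence $\P(\#\mathcal X\geq2)>0$.

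We have $\P(\rho(w)\geq r)=e^{-r^d\vol K}$ for each $w$, and $D_m$ is at distance $\ell_m-1$ from $\HH^-(0)$. By the Mecke formula, the expected number of $w\in\cN\cap\HH^-(0)$ such that $\overline B(w,\rho(w))$ meets $D_m$ tends to $0$ as $m\to\infty$. We can thus fix $m$ such that, with positive probability, there is no such $w$ and $\mathcal X\cap B(0,m)$ contains two distinct points $x,x'$, say with $h(x)\leq h(x')$.

On this event, let $\Pi$ and $\Pi'$ be the infinite backward paths ending at $x$ and $x'$. They lie in $\HH^-(0)$. They are disjoint, because a trajectory crosses level $0$ only once.

Let $Q\coloneqq\{w:|\bar w|\leq R_m,\ |h(w)|\leq R_m\}$. Delete each point of $\cN\cap Q$ independently with probability $1/2$, and add an independent Poisson process of intensity $1/2$ in $Q$. The resulting configuration $\cN'$ has the same law as $\cN$. With positive probability, the event above occurs, the surviving points in $Q$ are exactly those of $\Pi\cup\Pi'$, and a single point $y$ is added, with $y\in D_m$.

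In that case every edge of $\Pi$ and $\Pi'$ is also an edge for $\cN'$. Indeed, its endpoints survive, and $\|y-w\|\geq|y-w|>\rho(w)$ for its starting point $w$. By Lemma \ref{lem_funnel}, the new successors of $x$ and $x'$ lie in $Q$, hence in $\Pi\cup\Pi'\cup\{y\}$. Comparing heights, the successor of $x'$ is $y$, and the successor of $x$ belongs to $\Pi'\cup\{y\}$. The latter vertex is thus the image of two deep vertices of $\cN'$, namely $x$ and a vertex of $\Pi'$. This contradicts Lemma \ref{lem_deep}.

So almost surely no vertex is deep. Since out-degrees equal one, a simple path that crosses one edge backward must continue backward. Every infinite simple path is therefore a trajectory. In particular there is no bi-infinite path. As any two trajectories in the same tree eventually coincide, each tree has exactly one end.
\end{proof}

\begin{thebibliography}{CSST21}

\bibitem[BB07]{BB} F. Baccelli and C. Bordenave, \emph{The radial spanning tree of a Poisson point process}, Ann. Appl. Probab. \textbf{17} (2007), 305--359.

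\bibitem[BC16]{BC} V. Bally and L. Caramellino, \emph{Asymptotic development for the CLT in total variation distance}, Bernoulli \textbf{22} (2016), 2442--2485.

\bibitem[BM11]{BM} N. Bonichon and J.-F. Marckert, \emph{Asymptotics of geometrical navigation on a random set of points in the plane}, Adv. in Appl. Probab. \textbf{43} (2011), 899--942.

\bibitem[CSST21]{CSST} D. Coupier, K. Saha, A. Sarkar and V. C. Tran, \emph{The 2d-directed spanning forest converges to the Brownian web}, Ann. Probab. \textbf{49} (2021), 435--484.

\bibitem[CT13]{CT} D. Coupier and V. C. Tran, \emph{The 2D-directed spanning forest is almost surely a tree}, Random Structures Algorithms \textbf{42} (2013), 59--72.

\bibitem[ET60]{ET} P. Erd\H os and S. J. Taylor, \emph{Some problems concerning the structure of random walk paths}, Acta Math. Acad. Sci. Hungar. \textbf{11} (1960), 137--162.

\bibitem[Fla24]{Fla} L. Flammant, \emph{The directed spanning forest in the hyperbolic space}, Ann. Appl. Probab. \textbf{34} (2024), 46--102.

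\bibitem[FLT04]{FLT} P. A. Ferrari, C. Landim and H. Thorisson, \emph{Poisson trees, succession lines and coalescing random walks}, Ann. Inst. H. Poincar\'e Probab. Statist. \textbf{40} (2004), 141--152.

\bibitem[GJJ24]{GJJ} P. P. Ghosh, B. Jahnel and S. K. Jhawar, \emph{Large and moderate deviations in Poisson navigations}, arXiv:2403.14295.

\bibitem[GRS04]{GRS} S. Gangopadhyay, R. Roy and A. Sarkar, \emph{Random oriented trees: a model of drainage networks}, Ann. Appl. Probab. \textbf{14} (2004), 1242--1266.

\bibitem[GS25]{GS} T. Garcia-Sanchez, \emph{The Directed Spanning Forest: coalescence versus dimension}, arXiv:2507.13289.

\bibitem[GS26]{GS2} T. Garcia-Sanchez, \emph{Connected components and topological ends of stationary planar forests}, arXiv:2604.04672.

\bibitem[LP17]{LP} G. Last and M. Penrose, \emph{Lectures on the Poisson Process}, Cambridge University Press, 2017.

\bibitem[MPW16]{MPW} M. Menshikov, S. Popov and A. Wade, \emph{Non-homogeneous Random Walks: Lyapunov Function Methods for Near-Critical Stochastic Systems}, Cambridge University Press, 2016.

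\bibitem[Pro52]{Pro} Yu. V. Prokhorov, \emph{A local theorem for densities}, Dokl. Akad. Nauk SSSR \textbf{83} (1952), 797--800.

\bibitem[PS25]{PS} D. Pal and K. Saha, \emph{The two-dimensional $\ell_\infty$ Directed Spanning Forest}, arXiv:2503.02594.

\bibitem[RSS16]{RSS} R. Roy, K. Saha and A. Sarkar, \emph{Random directed forest and the Brownian web}, Ann. Inst. H. Poincar\'e Probab. Statist. \textbf{52} (2016), 1106--1143.

\end{thebibliography}

\end{document}
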